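\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{enumerate}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ee}{\mathrm{e}}
\newcommand{\clip}{\operatorname{clip}}
\newcommand{\KneserP}{\textsc{Kneser}}
\newcommand{\Agree}{\textsc{Agreeable-Set}}
\newcommand{\PPA}{\mathsf{PPA}}
\newcommand{\PPAD}{\mathsf{PPAD}}
\newcommand{\PPADS}{\mathsf{PPADS}}
\newcommand{\PPP}{\mathsf{PPP}}

\begin{document}

\title{{\bf The Kneser Problem is Hard Even with Polynomially Fewer Colors}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

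\begin{abstract}
By a theorem of Lov\'asz, the Kneser graph $K(n,k)$ has chromatic number $\chi=n-2k+2$. The $\KneserP$ problem asks for a monochromatic edge in a succinctly described coloring of this graph with $\chi-1$ colors. We prove that for every $\eps>0$, such an edge is $\PPAD$-hard to find even when only $\chi^{\eps}$ colors are used.

The same reduction shows that for $m$ items and $m^\eps$ agents with monotone utilities, it is $\PPAD$-hard to find an agreeable set of size $m/2+m^{1/2-\eps}$, although one of size $m/2+m^\eps/2$ always exists. It also shows that discrepancy $m^{1/2-\eps}$ is $\PPAD$-hard to achieve for Lipschitz set functions, so the exponent attained by a random coloring is optimal.

We further prove that the search problem for $3$-uniform Kneser hypergraphs lies in $\PPADS$, as does the one for graphs. Hence no relativizing argument shows that these problems are complete for $\PPA$-$3$ and $\PPA$, respectively. For higher uniformity we obtain the same membership with roughly half as many colors.
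\end{abstract}

\section{Introduction}

For integers $n\geq 2k$, the vertices of the Kneser graph $K(n,k)$ are the $k$-subsets of $[n]=\{1,\ldots,n\}$, and its edges are the pairs of disjoint sets. Lov\'asz~\cite{Lovasz78} used the Borsuk--Ulam theorem to show that its chromatic number is $n-2k+2$. Alon, Frankl, and Lov\'asz~\cite{AFL86} extended this to the $r$-uniform Kneser hypergraph, whose hyperedges consist of $r$ pairwise disjoint $k$-sets. These theorems give rise to total search problems. In $\KneserP^r$, a circuit describes a coloring with fewer colors than the chromatic number, and a monochromatic hyperedge has to be found. The case $r=2$ is called $\KneserP$.

Deng, Feng, and Kulkarni~\cite{DFK17} asked whether $\KneserP$ is complete for Papadimitriou's class $\PPA$~\cite{Papa94}. Filos-Ratsikas, Hollender, Sotiraki, and Zampetakis~\cite{FHSZ21} asked the analogous question about $\KneserP^p$ and $\PPA$-$p$ for a prime $p$. There were good reasons to expect positive answers. Consensus halving is $\PPA$-complete~\cite{FG19}, the analogue of $\KneserP$ for Schrijver graphs is $\PPA$-complete~\cite{Haviv21}, and $\KneserP^p$ belongs to $\PPA$-$p$~\cite{Haviv24}. On the algorithmic side, Haviv~\cite{Haviv22} solved $\KneserP$ in randomized time $n^{O(1)}\cdot k^{O(k)}$. To our knowledge, no hardness result for $\KneserP$ has been published. A related problem on generalized Kneser graphs was recently introduced by Alipour and Jafari~\cite{AJ26}, who leave its hardness open as well.

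The question also matters in fair division. Suppose that $\ell$ agents have monotone utility functions on the subsets of $m$ items. A set is {\em agreeable} if no agent strictly prefers its complement. Manurangsi and Suksompong~\cite{MS19} deduced from Lov\'asz's theorem that some agreeable set has at most $(m+\ell)/2$ items. The $\Agree$ problem asks to find such a set. It reduces to $\KneserP$, and it is solvable in polynomial time for additive utilities, for a constant number of agents~\cite{GHIMS20}, and for $\ell$ very close to $m$~\cite{Haviv22}.

A third problem of the same flavor comes from discrepancy theory. Call a set function {\em $1$-Lipschitz} if adding an item changes its value by at most $1$. Hollender, Manurangsi, Meka, and Suksompong~\cite{HMMS25}, and independently Dupr\'e la Tour and Fujii~\cite{DF25}, proved that for any $\ell$ such functions $g_i$ on the subsets of $[m]$, some set $S$ has {\em discrepancy} $\max_i|g_i(S)-g_i([m]\setminus S)|$ at most $O(\sqrt{\ell\log \ell})$. Their proofs are topological, whereas a random set gives only $O(\sqrt{m\log\ell})$. It is also shown in~\cite{HMMS25} that monotone utilities admit a {\em consensus halving up to $c$ goods} for $c=O(\sqrt{\ell\log\ell})$. This is a partition into two parts in which every agent values each part at least as much as the other part with some $c$ or fewer items removed. The hardness of finding one is posed there as an open problem.

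\subsection{Our Contribution}

Our main result says that $\KneserP$ remains intractable when the number of colors is far below the chromatic number.

\begin{theorem}\label{thm:kneser}
For every $\eps\in(0,\frac14]$, it is $\PPAD$-hard to find a monochromatic edge in a coloring of $K(n,k)$ with at most $n^\eps$ colors, where $n-2k\geq n^{1/2-\eps}$.
\end{theorem}
\noindent
In terms of the chromatic number $\chi$, these instances use at most $\chi^{4\eps}$ colors. We obtain similar gaps for the other problems above.

\begin{theorem}\label{thm:agree}
For every $\eps\in(0,\frac14]$, given $m$ items and at most $m^\eps$ agents with monotone utility functions, it is $\PPAD$-hard to find
\begin{enumerate}[(a).]
\item an agreeable set of size at most $m/2+m^{1/2-\eps}$, and
\item a consensus halving up to $m^{1/2-\eps}$ goods.
\end{enumerate}
\end{theorem}

\begin{theorem}\label{thm:disc}
For every $\eps\in(0,\frac14]$, given at most $m^\eps$ functions on the subsets of $[m]$ that are $1$-Lipschitz, it is $\PPAD$-hard to find a set of discrepancy at most $m^{1/2-\eps}$.
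\end{theorem}
\noindent
The exponent $1/2$ in Theorem~\ref{thm:disc} is achieved by a random set. So unless $\PPAD$ has randomized polynomial-time algorithms, no efficient algorithm improves on that exponent.

Our next result limits how much harder the Kneser problems can be. Recall that $\PPAD\subseteq\PPADS\subseteq\PPP$.

\begin{theorem}\label{thm:ppads}
The problems $\KneserP^2$ and $\KneserP^3$ lie in $\PPADS$. For every fixed $r\geq4$, so does the restriction of $\KneserP^r$ to colorings with at most $\frac{n-r(k-1)-1}{2r}$ colors.
\end{theorem}

The proof accesses the coloring only through queries. For every prime $p$, there is an oracle relative to which $\PPA$-$p$ is not contained in $\PPP$ (see~\cite{BCEIP98} for $p=2$ and~\cite{GKSZ20} in general). This yields negative black-box answers to the question of~\cite{DFK17} and to the case $p=3$ of the question of~\cite{FHSZ21}.

\begin{corollary}\label{cor:oracle}
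For each $p\in\{2,3\}$, there is an oracle relative to which $\KneserP^p$ is not hard for $\PPA$-$p$.
\end{corollary}

Our results stop short of a full classification. We do not know whether $\KneserP$ lies in $\PPAD$. We prove no hardness for $r\geq3$, and for primes $p\geq5$ we do not settle the question of~\cite{FHSZ21} with the full number of colors.

\subsection{Proof Overview}

\paragraph{Hardness.}
Theorems~\ref{thm:kneser}--\ref{thm:disc} all follow from one construction. We build $n^\eps$ odd $1$-Lipschitz functions on $\{\pm1\}^n$ for which it is hard to find a point where all of them are at most $n^{1/2-\eps}$ in absolute value.

Every $x\in\{\pm1\}^n$ has inner product of order $\sqrt n$ with many vectors of a fixed pseudorandom family. If we could select a few of these vectors in a way that is even in $x$ and changes slowly with $x$, the selected inner products would give the desired functions. Such a selection cannot succeed everywhere, but we can arrange that every point where it fails reveals an approximate Brouwer fixed point. This is in the spirit of the approximate Sperner problem of Gao, Roghani, Rubinstein, and Saberi~\cite{GRRS24}, whose instances have exponentially fine resolution. Here the resolution has to be coarser than $1/\sqrt n$.

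We start from Rubinstein's Euclidean fixed-point problem~\cite{Rub16} and use it to round almost all entries of a fractional vector to $0$ or $1$. Combining this rounding with expanders, we select few out of $m$ candidates with Lipschitz constant $m^{C}$, for some large constant $C$. To make this affordable, we place the candidates at the leaves of an $m$-ary tree of large constant depth, and select from the root downward. Each node receives scores computed directly from $x$, and never the output of another selection. The Lipschitz constants therefore do not multiply along a path. We pay $m^C$ only once, and this is a small power of the number of leaves.

\paragraph{Membership.}
Instead of a single partition of $[n]$ into $r$ parts, we consider a loop of partitions along which the parts are permuted cyclically. Shifting time is an action of the circle. The Borsuk--Ulam theorem for the circle counts zeros over the integers, which places it in $\PPADS$. We use it to find a loop in which the elements change parts rarely, and on which certain low-frequency statistics of every color vanish. Rare changes force some part to keep $k$ elements throughout a short time window. The vanishing statistics then force the color of these $k$ elements to appear in all $r$ parts.

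Our loops are modeled on necklace splitting~\cite{Alon87}, which was connected to Kneser hypergraphs in~\cite{Haviv24}. Loop spaces were used for graph coloring by Schultz~\cite{Schultz09}, the linear growth of the index of spaces of periodic orbits was studied by Tsukamoto, Tsutaya, and Yoshinaga~\cite{TTY23}, and a Kneser-type theorem for cyclic shifts was proved by P\'alv\"olgyi~\cite{Pal26}.

\subsection{Outline}

Section~\ref{sec:pre} fixes notation and states the results we rely on. Section~\ref{sec:odd} constructs the hard odd functions, and Section~\ref{sec:apps} derives Theorems~\ref{thm:kneser}--\ref{thm:disc} from them. Section~\ref{sec:ppads} proves Theorem~\ref{thm:ppads} and can be read independently of Sections~\ref{sec:odd} and~\ref{sec:apps}.

\section{Preliminaries}\label{sec:pre}

\subsection{Computational Models}

Colorings and set functions are given by Boolean circuits, and the size of the ground set is given in unary. A real or complex function is {\em efficient} if it can be evaluated to within $2^{-b}$ in time polynomial in $b$ and in the size of the instance.

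The class $\PPADS$ consists of the search problems that reduce to the following one~\cite{Papa94,BCEIP98}. We are given successor and predecessor circuits of a digraph with in-degrees and out-degrees at most $1$, together with a source, and must find a sink. The class $\PPAD$ is obtained by also accepting any other source.

\begin{definition}
In $\KneserP^r$, the input consists of integers $n\geq rk$ and a coloring $c:\binom{[n]}{k}\to[\ell]$ with $(r-1)\ell\leq n-r(k-1)-1$. The goal is to find $r$ pairwise disjoint sets of the same color.
\end{definition}

\subsection{Approximate Fixed Points}

For $y\in\R^q$, we write $\|y\|=(\frac1q\sum_j y_j^2)^{1/2}$ for the {\em normalized} Euclidean norm. Lipschitz constants of maps between cubes $[0,1]^q$ refer to this norm unless stated otherwise. We put $\clip(x)=\min(1,\max(0,x))$. The following is Rubinstein's Euclidean Brouwer theorem, rescaled to the unit cube.

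\begin{theorem}[\cite{Rub16}]\label{thm:rub}
There are constants $\gamma\in(0,1)$ and $L_0$ for which the following problem is $\PPAD$-hard. Given an efficient $L_0$-Lipschitz map $B:[0,1]^q\to[0,1]^q$, find a point $y$ with $\|B(y)-y\|\leq\gamma$.
\end{theorem}

\subsection{Expanders and Limited Independence}

We need two standard constructions (see, e.g.,~\cite{Vadhan12}).

\begin{fact}\label{fact:exp}
There is a constant $\Delta$ such that for every $m$, one can construct in time polynomial in $m$ a $\Delta$-regular multigraph on $[m]$ with the following property. For every set $D$ of at most $m/100$ vertices, at most $m/400$ vertices have all their neighbors in $D$.
\end{fact}

\begin{proof}
Take an explicit expander, with loops allowed, whose normalized adjacency matrix $M$ has all nontrivial eigenvalues at most $1/3$ in absolute value. For $\delta=|D|/m$ we have $\sum_v((M1_D)_v-\delta)^2\leq\delta m/9$. Every vertex with all its neighbors in $D$ contributes $(1-\delta)^2$ to this sum.
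\end{proof}

\begin{fact}\label{fact:sample}
For every constant $t$ and every large $n$, one can construct in polynomial time a list of $n^{10}$ tuples, each consisting of $t$ vectors from $\{\pm1\}^n$, with the following property. For every $x\in\{\pm1\}^n$, all but a $10/t$ fraction of the tuples contain a vector $a$ with $|\langle a,x\rangle|\geq\sqrt n/2$.
\end{fact}

\begin{proof}
Take a $4$-wise independent family of sign vectors $(a_\alpha)_{\alpha\in\F}$, indexed by a field of order $2^{4\lceil\log_2n\rceil}$. The second and fourth moments of $\langle a_\alpha,x\rangle$ are $n$ and at most $3n^2$. By the Paley--Zygmund inequality, $|\langle a_\alpha,x\rangle|\geq\sqrt n/2$ with probability at least $3/16$.

Fix distinct $\xi_1,\ldots,\xi_t\in\F$. For uniform $\alpha,\beta\in\F$, the vectors $a_{\alpha+\xi_i\beta}$ are pairwise independent, so by Chebyshev's inequality all of them fail with probability less than $5/t$. There are $|\F|^2\leq n^{10}$ pairs $(\alpha,\beta)$. Repeating their tuples as evenly as possible to fill the list at most doubles the failing fraction.
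\end{proof}

\section{Odd Functions with Hidden Zeros}\label{sec:odd}

A function $f$ on $\{\pm1\}^n$ is {\em odd} if $f(-x)=-f(x)$, and {\em even} if $f(-x)=f(x)$. It is {\em $L$-Lipschitz} if flipping one coordinate changes it by at most $L$. In this section we prove the following.

\begin{theorem}\label{thm:core}
For every $\eps\in(0,\frac14]$, the following problem is $\PPAD$-hard. We are given an even $n$ and circuits for $\ell\leq n^\eps$ odd $1$-Lipschitz functions $f_1,\ldots,f_\ell$ on $\{\pm1\}^n$, which form a family closed under negation. The goal is to find an $x$ with $\max_if_i(x)\leq n^{1/2-\eps}$.
\end{theorem}

Fix an instance $B:[0,1]^q\to[0,1]^q$ of the problem in Theorem~\ref{thm:rub}. Every map constructed below evaluates $B$ at polynomially many points, which are efficient functions of its input. We call an input {\em clean} if all these points $y$ satisfy $\|B(y)-y\|>\gamma/2$. From an input that is not clean we can find a solution for $B$ in polynomial time, by approximating and testing each of these points. All constants below are independent of $B$ and $q$.

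\subsection{Rounding Almost All Coordinates}

The first lemma uses $B$ to choose rounding thresholds that avoid most of the entries being rounded.

\begin{lemma}\label{lem:round}
For every $\beta\in(0,1)$ there are constants $T$ and $L$ such that for every multiple $m$ of $q^T$, there is an efficient $L$-Lipschitz map $R:[0,1]^m\to[0,1]^m$ with the following properties.
\begin{enumerate}[(a).]
\item If $w_j\leq1/4$ then $R(w)_j=0$, and if $w_j\geq3/4$ then $R(w)_j=1$.
\item If $w$ is clean, then at most $\beta m$ coordinates of $R(w)$ lie in $(0,1)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $T=\lceil104/(\beta\gamma)^2\rceil$ and $\Lambda=12/\gamma^2$, and identify $[m]$ with $[q]^T\times[m/q^T]$. The map $R$ updates $w$ in $T$ rounds. In round $t$, let $J_a$, for $a\in[q]$, be the set of indices whose $t$th component is $a$. Let $D_a$ and $N_a$ be the averages over $j\in J_a$ of $w_j(1-w_j)$ and of $w_j^2(1-w_j)$, respectively. Define
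\[
\bar w_a=\frac{N_a}{\max(D_a,\beta/16)},\qquad y_a=\clip(3\bar w_a-1),\qquad \theta_a=\frac{1+B(y)_a}{3},
\]
and replace each $w_j$ with $j\in J_a$ by $\clip(\frac12+\Lambda(w_j-\theta_a))$.

A change in $w$ changes $\bar w_a$ by at most $32/\beta$ times the average absolute change on $J_a$. Hence each round is $\Lambda(1+32L_0/\beta)$-Lipschitz, and $R$ has a constant Lipschitz constant. Since $\theta_a\in[\frac13,\frac23]$, each round sends $[0,\frac14]$ to $0$ and $[\frac34,1]$ to $1$. This proves (a), and shows that the set of fractional coordinates only shrinks.

For (b), consider round $t$. Let $u_a$ and $u'_a$ be the densities in $J_a$ of the fractional coordinates before and after the round. A coordinate that stays fractional satisfies $|w_j-\theta_a|<\frac1{2\Lambda}$ and $w_j(1-w_j)\geq\frac3{16}$. So if $u'_a\geq\beta/3$, then $D_a\geq\beta/16$, and $\bar w_a$ is the average of the $w_j$ with weights $w_j(1-w_j)\leq\frac14$. In that case
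\[
|y_a-B(y)_a|\leq3|\bar w_a-\theta_a|\leq\frac{\gamma^2}{8}+\frac{12}{\beta}(u_a-u'_a).
\]
We always have $|y_a-B(y)_a|\leq1$. Therefore, for a clean input and a uniform $a\in[q]$,
\begin{equation}\label{eq:round}
\frac{\gamma^2}{4}<\|y-B(y)\|^2\leq\Pr_a[u'_a<\beta/3]+\frac{\gamma^2}{8}+\frac{12}{\beta}\,\mathbb{E}_a[u_a-u'_a].
\end{equation}

Suppose that the set $V$ of coordinates that are fractional at the end has density more than $\beta$. Let $\sigma_t^2$ be the variance over $a$ of the density of $V$ in the set $J_a$ of round $t$. The components of a uniform index are independent, so the centered conditional expectations of $1_V$ on different components are orthogonal. This gives $\sum_t\sigma_t^2\leq\frac14$. As $u'_a$ is at least the density of $V$ in $J_a$, Chebyshev's inequality bounds the probability in~\eqref{eq:round} by $9\sigma_t^2/(4\beta^2)$. The expectations in~\eqref{eq:round} sum to at most $1$ over all rounds. Summing~\eqref{eq:round} over $t$ thus gives $T\gamma^2/8<13/\beta^2$, contradicting the choice of $T$.
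\end{proof}

From now on, $T$ and $L$ are the constants of Lemma~\ref{lem:round} for $\beta=1/(400\Delta)$, where $\Delta$ is given by Fact~\ref{fact:exp}.

\subsection{Selecting a Few Coordinates}

\begin{lemma}\label{lem:select}
There is a constant $C$ such that for every $m=2^sq^T$ with $s\geq1$, there is an efficient map $\sigma:[0,1]^m\to[0,1]^m$ with the following properties.
\begin{enumerate}[(a).]
\item $\|\sigma(w)-\sigma(w')\|_\infty\leq m^C\|w-w'\|_\infty$ for all $w,w'$.
\item At most $q^T$ coordinates of $\sigma(w)$ are nonzero, and $\sigma(w)_j=0$ whenever $w_j=0$.
\item If $w$ is clean and at least $99\%$ of its coordinates equal $1$, then some coordinate of $\sigma(w)$ equals $1$.
\end{enumerate}
\end{lemma}

\begin{proof}
We build a network with layers $0,\ldots,s$, where layer $i$ has $m_i=m/2^i$ slots and carries a vector $w^{(i)}\in[0,1]^{m_i}$. Start with $w^{(0)}=w$. Given $w^{(i)}$, let $p=R(w^{(i)})$, and take the graph of Fact~\ref{fact:exp} on $[m_i]$. A slot $v\in[m_i/2]$ of layer $i+1$ has an arc to each of the neighbors $v_1,\ldots,v_\Delta$ of $v$, viewed as slots of layer $i$. The $b$th arc has weight
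\[
\max\big(0,\ \min(2p_{v_b}-1,\ 1-2p_{v_1},\ldots,1-2p_{v_{b-1}})\big),
\]
and $w^{(i+1)}_v$ is the largest of these weights. Finally, $\sigma(w)_j$ is the maximum, over all paths from layer $s$ to slot $j$ of layer $0$, of $\clip(4\mu)$, where $\mu$ is the least weight on the path. It is $0$ if there is no such path, and it can be computed layer by layer.

The map from $w^{(i)}$ to $w^{(i+1)}$ is $L_1$-Lipschitz for $L_1=\sqrt{8\Delta}\,L$. Since $\|\cdot\|\leq\|\cdot\|_\infty\leq\sqrt m\,\|\cdot\|$ on every layer, each arc weight changes by at most $2\sqrt m\,L_1^s\|w-w'\|_\infty$. As $s\leq\log_2m$, item (a) follows.

An arc has positive weight only if it leads to the first neighbor with $p_{v_b}>1/2$. So every slot has at most one such arc, and at most $m_s=q^T$ paths have only positive weights. By Lemma~\ref{lem:round}(a), the head of an arc of positive weight carries a value larger than $1/4$. This proves (b).

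For (c), we show by induction that at least $99\%$ of the entries of each $w^{(i)}$ equal $1$. We have $w_v^{(i+1)}=1$ if $p$ is integral on all neighbors of $v$ and $w^{(i)}$ equals $1$ on one of them. The first condition fails for at most $\Delta\beta m_i=m_i/400$ slots, by Lemma~\ref{lem:round}(b). The second fails for at most $m_i/400$ slots, by Fact~\ref{fact:exp}. Together these are at most $1\%$ of the slots of layer $i+1$, as claimed.

Now start at a slot of layer $s$ that carries the value $1$, and follow the arcs of positive weight. Every slot visited carries a value larger than $1/4$, and outside layer $0$ this value is the weight of the next arc. The path therefore ends at a slot $j$ with $\sigma(w)_j=1$.
\end{proof}

\subsection{Selecting Down a Tree}

\begin{proof}[Proof of Theorem~\ref{thm:core}]
Define the constants $h=\lceil2C/\eps\rceil$, $H=10h$, and $t=10\cdot100^H$. Let $m=2^sq^T$, with $s\geq1$, be the smallest such number that exceeds both $q^{40T/\eps}$ and a sufficiently large constant. Put $n=m^h$ and $K=t\,q^{TH}$. Then $n$ is even and polynomial in $q$, and
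\begin{equation}\label{eq:param}
m^C\leq n^{\eps/2},\qquad K\leq t\,n^{\eps/4}.
\end{equation}
Consider the complete $m$-ary tree of depth $H$, and attach the tuples of Fact~\ref{fact:sample} to its $n^{10}$ leaves. Let $x\in\{\pm1\}^n$.

\paragraph{Scores.}
The score of a leaf is the maximum of $|\langle a,x\rangle|/\sqrt n$ over the vectors $a$ of its tuple. The score $s_v$ of an internal node $v$ is the $\lceil0.99m\rceil$th largest score of its children. Every score is an even and $2/\sqrt n$-Lipschitz function of $x$.

If a node has score less than $1/2$, then so do more than $1\%$ of its children. A root score less than $1/2$ would thus be shared by more than a $100^{-H}=10/t$ fraction of the leaves. By Fact~\ref{fact:sample}, the score of the root is at least $1/2$.

\paragraph{Selection.}
For an internal node $v$ with children $v1,\ldots,vm$, define $w^v\in[0,1]^m$ by
\[ w^v_j=\clip\big(1+4H(s_{vj}-s_v)\big). \]
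At least $99\%$ of its entries equal $1$. Give the tree edge from $v$ to $vj$ the weight $\sigma(w^v)_j$. For a leaf $\lambda$, let $\pi_\lambda(x)$ be the least weight on the path from the root to $\lambda$. By Lemma~\ref{lem:select}, the following hold.
\begin{itemize}
\item Each $\pi_\lambda$ is even and $16Hm^C/\sqrt n$-Lipschitz.
\item At most $q^{TH}$ leaves have $\pi_\lambda(x)>0$. All of them have score larger than $1/4$, because the score drops by less than $\frac1{4H}$ along an edge of positive weight.
\item If $x$ is clean, then some leaf has $\pi_\lambda(x)=1$.
\end{itemize}
For every leaf $\lambda$ and every vector $a$ of its tuple, put
\[ y_{\lambda,a}(x)=\pi_\lambda(x)\cdot\max\big(-1,\min(1,4\langle a,x\rangle/\sqrt n)\big). \]
These functions are odd and $24Hm^C/\sqrt n$-Lipschitz. At every $x$ at most $K$ of them are nonzero, and at a clean $x$ one of them equals $\pm1$.

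\paragraph{Compression.}
Number these functions $y_1,y_2,\ldots$, using indices at most $n^{11}$. Let $u=K\lceil11\log_2n\rceil$. For each of the first $u$ primes $p$ and each residue $b$ modulo $p$, define
\[ g_{p,b}(x)=\frac{\sqrt n}{48HKm^C}\sum_{j\equiv b\ (\mathrm{mod}\ p)}y_j(x). \]
Each $g_{p,b}$ is odd. It is also $1$-Lipschitz, since at most $2K$ summands are nonzero at either of two given points.

Suppose that $x$ is clean, and let $|y_j(x)|=1$. Any other index is congruent to $j$ modulo at most $11\log_2n$ primes. So for one of our primes, $y_j(x)$ is the only nonzero summand in its residue class. By~\eqref{eq:param}, it follows that
\[ \max_{p,b}|g_{p,b}(x)|=\Omega(n^{1/2-3\eps/4}). \]
Together with their negations, these functions number at most $u^3=O(n^{3\eps/4}\log^3n)$, which is at most $n^\eps$.

It remains to replace each function $g$ by one that is computed exactly. It is efficient, so a circuit of polynomial size computes some $\tilde g$ with $|\tilde g-g|\leq1/2$. The function $f(x)=(\tilde g(x)-\tilde g(-x))/4$ is odd and within $1/4$ of $g/2$, and hence it is $1$-Lipschitz. We output all these functions and their negations. At every clean $x$ their maximum exceeds $n^{1/2-\eps}$. So any solution is not clean, and it yields a solution for $B$.
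\end{proof}

\section{The $\KneserP$ and $\Agree$ Problems}\label{sec:apps}

Let $f_1,\ldots,f_\ell$ be an instance of the problem in Theorem~\ref{thm:core}. For $S\subseteq[n]$, write $f_i(S)$ for the value of $f_i$ at the vector that is $1$ on $S$ and $-1$ elsewhere, and write $\overline S=[n]\setminus S$. Thus $f_i(\overline S)=-f_i(S)$.

\begin{proof}[Proof of Theorem~\ref{thm:kneser}]
Let $D=\lfloor n^{1/2-\eps}\rfloor$ and $k=n/2-D$, so that $n-2k=2D\geq n^{1/2-\eps}$. Color a $k$-set $A$ by the smallest $i$ that maximizes $f_i(A)$. Suppose that $A$ and $A'$ are disjoint and both have color $i$. The sets $A$ and $\overline{A'}$ differ in $2D$ elements, so
\[ f_i(A)+f_i(A')=f_i(A)-f_i(\overline{A'})\leq2D. \]
Hence one of $A$ and $A'$ satisfies $\max_jf_j\leq D$, and is a solution.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:agree}]
Take $m=n$ items, and give agent $i$ the utility $u_i(S)=n+|S|-f_i(S)$. Adding an item changes $u_i$ by an amount in $[0,2]$. An odd $1$-Lipschitz function is bounded by $n/2$ in absolute value, so $u_i$ is non-negative. We have
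\[ u_i(S)-u_i(\overline S)=2\big(|S|-n/2-f_i(S)\big). \]
An agreeable set therefore satisfies $\max_if_i(S)\leq|S|-n/2$, which proves (a).

If $(S,\overline S)$ is a consensus halving up to $c$ goods, then $|u_i(S)-u_i(\overline S)|\leq2c$ for all $i$. Applying this to the agents of $f_i$ and of $-f_i$ gives $|f_i(S)|\leq c$, which proves (b).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:disc}]
With respect to the functions $f_i$, a set $S$ has discrepancy $2\max_i|f_i(S)|$.
\end{proof}

\section{Kneser Hypergraphs and $\PPADS$}\label{sec:ppads}

In this section we write $\ee(x)=\exp(2\pi\sqrt{-1}\,x)$ and $\{x\}=x-\lfloor x\rfloor$, and we let $\mathbb S_N=\{z\in\C^{N+1}:\|z\|_\infty=1\}$. A function $F:\mathbb S_N\to\C$ has {\em weight} $h$ if $F(\ee(x)z)=\ee(hx)F(z)$ for all real $x$.

\subsection{The Borsuk--Ulam Theorem for the Circle}

It is classical that any $N$ continuous functions of positive weights on $\mathbb S_N$ have a common zero. We make the usual Euler class argument effective. It produces exponentially many known sources, which is why we obtain $\PPADS$. For polynomially many sources one would obtain $\PPAD$, by a result of Goldberg and Hollender~\cite{GH21}.

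\begin{lemma}\label{lem:circle}
Let $F_1,\ldots,F_N:\mathbb S_N\to\C$ be efficient $\Lambda$-Lipschitz functions of positive integer weights $h_1,\ldots,h_N$, and let $\eps>0$, where $\Lambda$, $\eps$, and the weights are given in binary. Finding a point $z$ with $|F_s(z)|\leq\eps$ for all $s$ is in $\PPADS$.
\end{lemma}

\begin{proof}
For $a,b\in\R^N$, consider the polynomial
\[ \prod_{t=1}^N\ee(\lfloor a_t\rfloor b_t)\Big(1-\{a_t\}+\{a_t\}\,\ee(b_t)+\{a_t\}(1-\{a_t\})X\Big), \]
whose coefficients are continuous in $(a,b)$. Each linear factor has a coefficient of modulus at least $3/16$. By the multiplicativity of the Mahler measure, the product has a coefficient of modulus $2^{-O(N)}$. Let $z(a,b)\in\mathbb S_N$ be its normalized coefficient vector. The map $z$ is $2^{O(N)}$-Lipschitz on $[0,1]^{2N}$. It is $1$-periodic in each $b_t$, and adding $1$ to $a_t$ multiplies it by $\ee(b_t)$.

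Choose an integer $G>8N\max_sh_s$, with polynomially many bits, such that each $F_s\circ z$ varies by at most $\eps/100$ on every subcube of $[0,1]^{2N}$ of side $1/G$. Divide the torus $\mathbb T=\R^{2N}/\Z^{2N}$ into such subcubes, and take the Freudenthal triangulation of $\mathbb T\times[0,1]$, with a single step in the last direction. The vertices of each simplex are ordered along a monotone path. We use integer and real cochains on this ordered complex, with coboundary $\delta$ and the cup product. Points of $\mathbb T$ are represented in $[0,1)^{2N}$.

\paragraph{The cocycles.}
For an edge $(p,p')$, let $\xi_t(p,p')\in\{0,1\}$ indicate whether the coordinate $a_t$ wraps around from $1-1/G$ to $0$. Let $\eta_t$ be the same indicator for $b_t$. These are $1$-cocycles. Define
\[ \omega=\sum_t\xi_t\cup\eta_t,\qquad \alpha(p,p')=\sum_t\xi_t(p,p')\,b_t(p'). \]
On a triangle we have $\delta\alpha(p,p',p'')=-\sum_t\xi_t(p,p')\,(b_t(p'')-b_t(p'))$, and so $|\delta\alpha-\omega|\leq N/G$.

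For a vertex $p$ of the top $\mathbb T\times\{1\}$, compute a rational $\varphi_s(p)\in[0,1)$ that approximates $\frac1{2\pi}\arg F_s(z(p))$ to within $1/100$, modulo $1$, whenever $|F_s(z(p))|\geq\eps/4$. On the edges of the top, let $\beta_s$ be a nearest integer to $\delta\varphi_s+h_s\alpha$. On all other edges, let $\beta_s=0$. Then $c_s=h_s\omega-\delta\beta_s$ is an integer $2$-cocycle.

We claim that $c_s$ vanishes on all triangles of a top simplex that has a vertex where $|F_s\circ z|\geq\eps/2$. Indeed, when we move continuously from $p$ along an edge $(p,p')$, the function $F_s\circ z$ arrives at the value $\ee(h_s\alpha(p,p'))F_s(z(p'))$. Its argument hardly changes on the way, so $\delta\varphi_s+h_s\alpha$ is within $1/8$ of $\beta_s$ on this edge. On a triangle we get $|c_s|\leq3/8+h_sN/G<1$, as claimed.

Consequently, if the $2N$-cocycle $c=c_1\cup\cdots\cup c_N$ is nonzero on a top simplex, then each vertex of that simplex gives a solution.

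\paragraph{The flow.}
Orient $\mathbb T\times[0,1]$, and regard $c$ as an integer flow across the $2N$-simplices. Since $\delta c=0$, the flow is conserved in every $(2N+1)$-simplex.

On the bottom $\mathbb T\times\{0\}$ we have $c=h_1\cdots h_N\,\omega^N$. The cochain $\omega^N$ equals $1$ on the simplices whose path wraps around in the directions $a_{\pi(1)},b_{\pi(1)},\ldots,a_{\pi(N)},b_{\pi(N)}$, in this order, for a permutation $\pi$. It vanishes on the other simplices. These $N!$ orders differ by even permutations, so the corresponding simplices have the same orientation. After a global change of sign, flow only enters through the bottom, and we know a simplex through which it does.

Create one node for each unit of flow across each $2N$-simplex. Within each $(2N+1)$-simplex, match the incoming units to the outgoing ones in lexicographic order. The values of $c$ have polynomially many bits and are computable in polynomial time, so the same holds for successors and predecessors. We know a source, and every sink is a unit that leaves through the top, which gives a solution.
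\end{proof}

\subsection{Low Frequencies}

For a function $g$ on $\R/\rho\Z$, let $\widehat g(m)=\frac1\rho\int_0^\rho g(\theta)\ee(-m\theta/\rho)\,d\theta$. The next lemma is a quantitative form of two classical facts about trigonometric moments.

\begin{lemma}\label{lem:fourier}
Let $\rho,\Lambda,M\geq1$, and let $g:\R/\rho\Z\to\R$ be $\Lambda$-Lipschitz with $\max|g|\geq\kappa$, where $0<\kappa\leq1$. Suppose that
\begin{enumerate}[(a).]
\item $g$ has mean zero and changes sign at most $2M$ times, or
\item $g$ is non-negative and vanishes on an arc of length $\rho/(M+1)$.
\end{enumerate}
Then $|\widehat g(m)|\geq(\kappa/(2M\Lambda\rho))^{O(M)}$ for some $1\leq m\leq M$.
\end{lemma}

\begin{proof}
We find a product $p(\theta)=\pm\prod_j\sin(\pi(\theta-\theta_j)/\rho)$ of an even number, at most $2M$, of factors, such that $gp\geq0$ and $\widehat g(0)\widehat p(0)=0$. Such a product is a trigonometric polynomial of degree at most $M$ with $|p|\leq1$.

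In case (a), put one $\theta_j$ at each sign change. In case (b), take $M+1$ equally spaced points that include the endpoints of the arc. Use each of the two endpoints once and every other point twice. Then $p$ has constant sign outside the arc. It has mean zero because it vanishes at $M+1$ equally spaced points.

There is an arc of length $\kappa/\Lambda$ on which $|g|\geq\kappa/2$. At least half of this arc is at distance at least $\kappa/(8M\Lambda)$ from all the $\theta_j$. Hence $\frac1\rho\int gp\geq(\kappa/(2M\Lambda\rho))^{O(M)}$. By Parseval's identity, this quantity is at most $2\sum_{m=1}^M|\widehat g(m)|$.
\end{proof}

\subsection{Loops of Partitions}

Fix $r$ and a coloring $c:\binom{[n]}k\to[\ell]$. Put $d=n-r(k-1)-1$ and $P=2n+2$, and let $N$ be an integer with $2\leq 2N\leq dP$.

Every $z\in\mathbb S_N$ defines a loop of partitions as follows. Write $z_t=|z_t|\,\ee(v_t/r)$ and $\rho_t=\max(0,2|z_t|-1)$. For $j\in[n]$ and $\theta\in\R/r\Z$, let $t$ be the smallest index satisfying
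\[ j-1+\{\theta+v_t\}<n\rho_t. \]
Such an index exists, since some $\rho_t$ equals $1$. Put $x_j(\theta)=\lfloor\theta+v_t\rfloor\bmod r$ and $A(\theta)=\{j:x_j(\theta)=0\}$. We have $x_j(\theta+1)=x_j(\theta)+1$ modulo $r$, so the sets $A(\theta),\ldots,A(\theta+r-1)$ partition $[n]$. Multiplying $z$ by $\ee(\tau/r)$ replaces $A(\theta)$ with $A(\theta+\tau)$.

Let $\mu_j(\theta)$ be the measure of the set of times $\tau\in[\theta,\theta+\frac1{P-1}]$ with $j\notin A(\tau)$. Put $\eta=1/(2P^2)$, and for $s\in[0,\eta]$ let $C_s(\theta)=\{j:\mu_j(\theta)\leq s\}$. If this set has at least $k$ elements, we call its $k$ smallest elements a {\em candidate} at time $\theta$. Let $w_i(\theta)$ be the probability, for a uniform $s\in[0,\eta]$, that $C_s(\theta)$ yields a candidate of color $i$.

Moving $z$ by $\eps$ changes each $x_j$ on a set of measure $O(nN\eps)$, because $v_t$ matters only when $|z_t|>1/2$. Changing all the $\mu_j(\theta)$ by at most $\eps$ changes $w_i(\theta)$ by at most $n\eps/\eta$. So $w_i(\theta)$ is Lipschitz in both $z$ and $\theta$, with constants polynomial in $n$.

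If all $|z_t|$ and $v_t$ are rational, then the functions $\mu_j$ and $w_i$ are piecewise linear with polynomially many pieces, and can be computed in polynomial time. In that case there are only polynomially many candidates, and we can list them.

We say that $z$ is {\em successful} if there are a color $i$ and a closed arc $I$ of length $1/P$ such that $w_i$ is positive somewhere on each of the arcs $I,I+1,\ldots,I+r-1$.

\begin{lemma}\label{lem:loops}
For every $z\in\mathbb S_N$, the following hold.
\begin{enumerate}[(a).]
\item There are $i$ and $\theta$ with $w_i(\theta)\geq1/\ell$.
\item If $z$ is successful, then some $r$ candidates form a monochromatic hyperedge.
\end{enumerate}
\end{lemma}

\begin{proof}
Call an index $t$ full for $j$ if $n\rho_t\geq j$, and partial for $j$ if $j-1<n\rho_t<j$. In a unit of time, $x_j$ jumps at most once for its first full index, and at most twice for each of its partial indices. One of the $N+1$ indices is full for all $j$, and every other index is partial for at most one $j$. The total number of jumps in a unit of time is thus at most
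\[ n+2N\leq n+dP<(d+1)(P-1). \]
So in some open window $(\theta,\theta+\frac1{P-1})$ at most $d$ of the functions $x_j$ jump. The others, at least $r(k-1)+1$ in number, are constant there, and $k$ of them have the same value. Hence $|C_0(\theta+a)|\geq k$ for some integer $a$. Then $\sum_iw_i(\theta+a)=1$, which proves (a).

For (b), let $\theta,\theta'\in I$ and let $a,a'$ be distinct modulo $r$. The windows of length $\frac1{P-1}$ that start at $\theta$ and at $\theta'$ overlap in length at least $\frac1{P(P-1)}>2\eta$. An element of $C_s(\theta+a)\cap C_{s'}(\theta'+a')$ would therefore belong to both $A(\tau+a)$ and $A(\tau+a')$ for some $\tau$ in the overlap, which is impossible. So the $r$ candidates of color $i$ supplied by the definition of success are pairwise disjoint.
\end{proof}

\subsection{The Reduction}

\begin{proof}[Proof of Theorem~\ref{thm:ppads}]
To each color $i$ we attach a list of efficient functions of $z$ that have positive weights. The number of bits in the weights and in the Lipschitz constants will be polynomial in $n$. We let $N$ be the total number of functions, and check in each case that $2N\leq dP$. The lists will have the following property.
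\begin{quote}
$(*)$\quad If $z$ is not successful and $\max w_i\geq1/\ell$, then some function in the list of color $i$ has modulus at least $2^{-\mathrm{poly}(n)}$ at $z$.
\end{quote}
This suffices. By Lemma~\ref{lem:circle}, we can find in $\PPADS$ a point at which all the functions are below half of this bound. We move it slightly so that all $|z_t|$ and $v_t$ are rational. By Lemma~\ref{lem:loops}(a) and $(*)$, the resulting point is successful. By Lemma~\ref{lem:loops}(b), trying all $r$-tuples of candidates finds a solution.

Note that $\widehat{w_i}(m)$, as a function of $z$, is efficient and has weight $m$.

\paragraph{The case $r\geq4$.}
The list consists of $\widehat{w_i}(m)$ for $1\leq m<rP$. Here $2r\ell\leq d$, so $2N\leq dP$. If $z$ is not successful, then $w_i$ vanishes on an arc of length $1/P$, and Lemma~\ref{lem:fourier}(b) gives $(*)$.

\paragraph{The case $r=2$.}
The list consists of $\widehat{w_i}(m)$ for the odd $m$ with $1\leq m<P$, so $2N=\ell P\leq dP$. Let $g(\theta)=w_i(\theta)-w_i(\theta+1)$. Then $\widehat g(m)$ equals $2\widehat{w_i}(m)$ for odd $m$, and $0$ for even $m$. If $z$ is not successful, then $\max|g|=\max w_i$, and any two points at which $g$ has opposite signs are more than $1/P$ apart. So $g$ changes sign at most $2(P-1)$ times on $\R/2\Z$, and Lemma~\ref{lem:fourier}(a) gives $(*)$.

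\paragraph{The case $r=3$.}
Let $V(\theta)$ be the maximum of $w_i$ on $[\theta-\frac1{2P},\theta+\frac1{2P}]$, and define
\[ g(\theta)=\max\Big(0,\ 1-\ell\max_{a\in\{0,1,2\}}V(\theta+a)\Big),\qquad \zeta(\theta)=\sum_{a=0}^2\ee(-a/3)\,V(\theta+a). \]
We view $g$ as a function on $\R/\Z$. The list starts with $\widehat g(m)$ for $1\leq m<P$, which has weight $3m$.

One more function is added to the list. Let $\kappa=\min_\theta|\zeta(\theta)|$. If $\kappa>\frac1{4\ell}$, write $\zeta=|\zeta|\,\ee(\phi)$ with $\phi:\R\to\R$ continuous, and put
\[ \nu=\phi(3)-\phi(0),\qquad \psi=\frac13\int_0^3\phi(\theta)\,d\theta. \]
Since $\zeta(\theta+1)=\ee(1/3)\zeta(\theta)$, the winding number $\nu$ is congruent to $1$ modulo $3$, and in particular is nonzero. Since $\zeta$ is Lipschitz, $|\nu|\leq\nu_0$ for a fixed integer $\nu_0$ that is polynomial in $n$. Let $h=\nu_0!$, and define
\[ F=\Big(\kappa-\frac1{4\ell}\Big)\,\ee(h\psi/\nu). \]
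If $\kappa\leq\frac1{4\ell}$, let $F=0$.

The number $\psi$ is defined modulo $1$ and $h/\nu$ is an integer, so $F$ is well defined. Shifting time by $\tau$ adds $\nu\tau/3$ to $\psi$, so $F$ has weight $h$. Where $\kappa>\frac1{4\ell}$, a uniform change in $\zeta$ of size $\eps\leq\frac1{8\ell}$ preserves $\nu$ and moves $\psi$ by $O(\ell\eps)$. Hence $F$ is $h\cdot\mathrm{poly}(n)$-Lipschitz. It is efficient because $\zeta$ is piecewise linear, so that $\psi$ has a closed form on each piece. Each list has $P$ functions, and $2N=2\ell P\leq dP$.

It remains to verify $(*)$. If $\max w_i\geq1/\ell$, then $g$ vanishes on an arc of length $1/P$. If moreover $\max g\geq1/2$, then Lemma~\ref{lem:fourier}(b) applies to $g$ and we are done. Otherwise, for every $\theta$ one of $V(\theta),V(\theta+1),V(\theta+2)$ exceeds $\frac1{2\ell}$. As $z$ is not successful, another of these three numbers is $0$. Therefore $|\zeta(\theta)|\geq\frac{\sqrt3}{4\ell}$ for all $\theta$, and $|F|\geq\frac1{6\ell}$. This completes the proof.
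\end{proof}

\end{document}
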